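\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{AThm}{Theorem}
\renewcommand{\theAThm}{\Alph{AThm}}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Quest}{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\title{Total Curvature of Shortest Paths on Convex Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how much a shortest path on a convex hypersurface in $\R^n$ can turn. We show that its total curvature is bounded by a constant depending only on $n$. For $n=3$ this is a theorem of Lebedeva and Petrunin, and we settle all higher dimensions. More precisely, the total curvature is comparable to the deviation of the initial and final velocities from the mean velocity. We also show that the optimal bound grows at least exponentially with $n$. Both results rest on differential inequalities for versions of Clairaut's integral.
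\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Shortest paths on the boundary of a convex body are classical objects of convex geometry. They are also basic in computational geometry, where they describe optimal motion around an obstacle. Such a path is straight from the intrinsic point of view, but it bends in the ambient space. In this paper we ask whether the total amount of bending can be bounded independently of the body.

As a first example, take a round cylinder in $\R^3$. By Clairaut's relation, the component of the velocity perpendicular to the axis has constant size $c\leq1$ along a unit speed geodesic. A geodesic which winds $N$ times around the axis therefore has total curvature $2\pi Nc$. This is unbounded, but a shortest path has $N\leq\frac12$, so it turns by at most $\pi$.

This argument does not survive the loss of symmetry. On suitable convex surfaces, shortest paths spiral arbitrarily often around the segment joining their endpoints \cite{BKZ}. In higher dimensions there is no winding number at all, and a body may be thin at many different scales in different directions. Our results, Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} below, amount to the following.

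\begin{Thm}[Informal summary]
Consider shortest paths on convex hypersurfaces in $\R^n$.
\begin{itemize}
\item Their total curvature is bounded in terms of $n$ alone.
\item Up to a factor depending on $n$, it can be read off from the length and the positions and velocities at the two ends.
\item It can be exponentially large in $n$.
\end{itemize}
\end{Thm}

\subsection{Setting}

Let $n\geq3$. A \textbf{convex hypersurface} is the boundary $\partial K$ of a closed convex set $K\subsetneq\R^n$ with non-empty interior. We assume neither smoothness nor compactness, so polytopes are included. A \textbf{shortest path} is a curve $\gamma:[0,L]\to\partial K$, $L>0$, of least length among all curves in $\partial K$ with the same endpoints. It has unit speed unless we say otherwise.

\begin{Def}
The \textbf{total curvature} $\kappa(\gamma)$ is the supremum, over all polygonal lines inscribed in $\gamma$, of the sum of their exterior angles. We let $\kappa_n$ be the supremum of $\kappa(\gamma)$ over all shortest paths on all convex hypersurfaces in $\R^n$.
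\end{Def}

For smooth curves $\kappa(\gamma)=\int|\ddot\gamma|\,dt$. If $\kappa(\gamma)$ is finite then $\gamma$ has one-sided derivatives everywhere, they are the one-sided limits of $\dot\gamma$, and the variation of $\dot\gamma$ is at most $\kappa(\gamma)$. Total curvature is lower semicontinuous under uniform convergence. See \cite{Sul} for these facts.

\subsection{Results}

\begin{AThm}[Uniform bound]\label{thm:A}
For every $n$ we have $\kappa_n<\infty$.
\end{AThm}

We prove a stronger estimate, which also has content for almost straight paths.

\begin{AThm}[Comparison with the end velocities]\label{thm:B}
For every $n$ there is a constant $C_n$ with the following property. Let $\gamma:[0,L]\to\partial K$ be a shortest path on a convex hypersurface in $\R^n$, and put
\[
m=\frac{\gamma(L)-\gamma(0)}L,\qquad \Theta(\gamma)=|\dot\gamma(0)-m|+|\dot\gamma(L)-m|.
\]
Then
\[
\Theta(\gamma)\leq\kappa(\gamma)\leq C_n\,\Theta(\gamma).
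\]
\end{AThm}

The dependence on the dimension cannot be removed.

\begin{AThm}[Growth with the dimension]\label{thm:C}
For every $n$ we have $\kappa_n\geq\pi\,2^{(n-2)/2}$.
\end{AThm}

\subsection{Methods, outline of proofs}

Our lower bound uses an idea of Grieser and Lye \cite{GL}, who study geodesics winding around a conical or cuspidal singularity. Their metrics need have no symmetry, so Clairaut's integral is not conserved. They replace the conservation law by a differential inequality and combine it with a monotonicity coming from convexity of the profile. This is enough to control the winding.

For the upper bound we take the Clairaut integral of a cone, and place the vertex at an endpoint of the arc under consideration. Convexity of $K$ makes this quantity monotone. As a result, the velocity cannot start near its mean value, move far away and return, if its variance is small. On the other hand, when the velocity and the normal of a shortest path almost recur, the variance is small, since otherwise there is a shortcut through two tangent hyperplanes. Together these facts exclude helix-like behaviour: on every arc, the velocity makes only boundedly many moves of a given relative size.

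It remains to sum the contributions of all scales without loss. We do this by a double induction, on the dimension of a subspace close to all the normals and on the number of small caps of the sphere which the normals visit.

For the lower bound we use the idea of \cite{GL} in almost its original form. We construct a convex hypersurface which is close to a cone with slowly varying cross section. A Clairaut estimate shows that a suitable shortest path is almost radial. Its velocity then follows a prescribed gradient line of a convex function, and such lines can be very long.

Section \ref{sec:geom} reduces the upper bound to smooth hypersurfaces. Section \ref{sec:eq} derives the estimates that we need from the geodesic equation. The main theorems are proved in Section \ref{sec:proofs}, and Section \ref{sec:disc} comments on the constants and the hypotheses.

\subsection{Related work and further remarks}

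The study of the total curvature of geodesics on convex surfaces goes back to Liberman \cite{Lib}. Usov \cite{Usov} gave a sharp bound for graphs of Lipschitz convex functions. In any dimension, if a smooth $K$ lies between concentric balls of radii $r<R$ about the origin, then differentiating $\ip\gamma{\dot\gamma}$ gives $\kappa(\gamma)\leq(L+2R)/r$. Bounds of this kind degenerate for thin bodies.

The question of a uniform bound in $\R^3$ was raised by Agarwal, Har-Peled, Sharir and Varadarajan \cite{AHSV}, by Hershberger and Suri \cite{HS} and by Pach \cite{Pach}. B\'ar\'any, Kuperberg and Zamfirescu \cite{BKZ} showed that $\kappa_3>2\pi$. The closest earlier result is that of Lebedeva and Petrunin \cite{LP}, who proved $\kappa_3<\infty$. Their proof applies the Gauss--Bonnet formula to discs bounded in part by the geodesic, and so is specific to surfaces. To our knowledge, the finiteness of $\kappa_n$ was open for every $n\geq4$. Our argument does not use \cite{LP}.

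Several of our tools have precedents. Lemma \ref{lem:clairaut} is a relative of Liberman's lemma, and paths through two supporting planes are used in \cite{HS}. Cutting a sequence into blocks which contain every colour is a standard device in combinatorics on words, see \cite{Brown,Simon}.

Gradient lines of convex functions, and more generally self-contracted curves, have length bounded in terms of their diameter and the dimension \cite{MP,DDDL}. In that subject, induction on the dimension appears in \cite{ST} and Ramsey's theorem in \cite{Zol}. Lemma \ref{lem:potential} is a smooth spherical variant of a result of Durand-Cartagena and Lemenant \cite{DL}, with a smoothing step as in \cite{Gho}. As far as we recall, exponentially long self-contracted curves have been announced by S.~Bubeck and collaborators, and we claim no novelty for Lemma \ref{lem:long}. The new point in Theorem \ref{thm:C} is that such curves are traced by velocities of shortest paths.

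\section{Convex hypersurfaces and their shortest paths}\label{sec:geom}

We use two standard facts. First, the nearest point projection onto $K$ is $1$-Lipschitz and maps the complement of the interior of $K$ to $\partial K$. Hence a shortest path is no longer than any curve with the same endpoints which avoids the interior of $K$. Second, a compact convex hypersurface is a limit of smooth ones and therefore an Alexandrov space of non-negative curvature, so its shortest paths do not branch \cite[Chapter 10]{BBI}. In particular, an interior subarc of a shortest path is the only shortest path between its endpoints.

\begin{Lem}\label{lem:approx}
Let $\gamma:[0,L]\to\partial K$ be a shortest path and $0<s_0<t_0<L$. There are shortest paths $\gamma_i$ on smooth compact convex hypersurfaces, parametrised on $[s_0,t_0]$ with constant speeds tending to $1$, such that $\gamma_i\to\gamma$ uniformly and $\dot\gamma_i\to\dot\gamma$ almost everywhere on $[s_0,t_0]$.
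\end{Lem}

\begin{proof}
After intersecting $K$ with the ball of radius $2L$ about $\gamma(0)$ and translating, we may assume that $K$ is compact and has $0$ as an interior point. Choose smooth convex bodies $K\subset K_i\subset(1+\frac1i)K$. Project the curve $(1+\frac1i)\gamma|_{[s_0,t_0]}$ to $\partial K_i$, and let $\gamma_i$ be a shortest path with the same endpoints as the projection. Its speed is at most $1+\frac1i$.

A subsequence converges uniformly to a $1$-Lipschitz curve in $\partial K$ from $\gamma(s_0)$ to $\gamma(t_0)$. This must be a unit speed shortest path, so it equals $\gamma|_{[s_0,t_0]}$ and the speeds tend to $1$. Now $\dot\gamma_i\to\dot\gamma$ weakly in $L^2$ with convergence of norms. The convergence is therefore strong, and holds almost everywhere along a further subsequence.
\end{proof}

From here until the end of Subsection \ref{subsec:induction}, $\gamma$ is a shortest path on a \emph{smooth} convex hypersurface $\partial K$. We write $v=\dot\gamma$, and $\nu(t)$ for the outer unit normal at $\gamma(t)$. All intervals are compact subintervals of $[0,L]$. For an interval $I=[s,t]$ we put
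\[
\kappa(I)=\int_I|\dot v|,\qquad \omega(I)=\diam v(I),
\]
and call $\omega(I)$ the \textbf{oscillation}. It depends continuously on the endpoints and is subadditive for adjacent intervals. If $s<t$ we also define the mean velocity and the standard deviation $\beta(I)\geq0$ by
\[
m(I)=\frac{\gamma(t)-\gamma(s)}{t-s},\qquad
\beta(I)^2=\frac1{t-s}\int_I|v-m(I)|^2=1-|m(I)|^2 .
\]
Since $m(I)$ lies in the convex hull of $v(I)$, we have $|v-m(I)|\leq\omega(I)$ on $I$. Our goal is to bound $\kappa(I)$ by a multiple of $\omega(I)$.

\section{Geodesic equations}\label{sec:eq}

The geodesic equation and the convexity of $K$ say that
\begin{equation}\label{eq:geod}
\dot v=-k\nu\ \text{ with }k\geq0,\qquad \ip v\nu=0,\qquad \ip{p-\gamma}{\nu}\leq0\ \text{ for all }p\in K.
\end{equation}

\subsection{Clairaut's integral without symmetry}

For $p\in K$ and $c\in\R$ consider
\[
J(\sigma)=p-\gamma(\sigma)-(c-\sigma)v(\sigma).
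\]

\begin{Lem}\label{lem:clairaut}
The function $|J(\sigma)|$ is non-increasing for $\sigma\leq c$ and non-decreasing for $\sigma\geq c$.
\end{Lem}

\begin{proof}
By \eqref{eq:geod} we have $\dot J=(c-\sigma)k\nu$, so $\frac d{d\sigma}|J|^2=2(c-\sigma)\,k\,\ip{p-\gamma}\nu$.
\end{proof}

On a cone with vertex $p$ the last factor vanishes, so $|J|$ is constant. If $c$ is the time of closest approach to $p$, this constant is the Clairaut integral $r\cos\theta$ of \cite{GL}. In general we have two monotone quantities at our disposal, one for each end of an arc.

\begin{Lem}\label{lem:valley}
Let $I=[s,t]$ with $s<t$, let $m=m(I)$, and let $s\leq\rho\leq\sigma\leq\tau\leq t$. Then
\begin{align}
|v(\sigma)-m|&\leq|v(s)-m|+|v(t)-m|,\label{eq:ends}\\
|v(\sigma)-m|&\leq|v(\rho)-m|+|v(\tau)-m|+2\beta(I).\label{eq:valley}
\end{align}
\end{Lem}

\begin{proof}
Let $J_s$ and $J_t$ be the function $J$ for $(p,c)=(\gamma(s),s)$ and $(\gamma(t),t)$ respectively. Then $J_t(\sigma)-J_s(\sigma)=(t-s)(m-v(\sigma))$. Lemma \ref{lem:clairaut} gives
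\[
(t-s)|v(\sigma)-m|\leq|J_t(\rho)|+|J_s(\tau)|
=\Bigl|\int_\rho^t\bigl(v-v(\rho)\bigr)\Bigr|+\Bigl|\int_s^\tau\bigl(v-v(\tau)\bigr)\Bigr|.
\]
For $\rho=s$, $\tau=t$ this is \eqref{eq:ends}. In general, \eqref{eq:valley} follows from the triangle inequality and $\int_I|v-m|\leq(t-s)\beta(I)$.
\end{proof}

\subsection{Estimates for two points with similar normals}

\begin{Lem}\label{lem:two}
Let $I=[s,t]$. For every $u\in\R^n$,
\begin{equation}\label{eq:mon}
\ip{v(s)-v(t)}u\geq-\bigl(|u-\nu(s)|+|u-\nu(t)|\bigr)\,\omega(I).
\end{equation}
If $s<t$ and $|\nu(s)-\nu(t)|\leq1$ then
\begin{equation}\label{eq:wedge}
\beta(I)\leq|v(s)-v(t)|+|\nu(s)-\nu(t)|\,\omega(I).
\end{equation}
\end{Lem}

\begin{proof}
We may assume $\ell=t-s>0$. Write $m=m(I)$. By \eqref{eq:geod} the numbers
\[
\alpha_-=\ip{v(s)-m}{\nu(s)}=-\ip m{\nu(s)},\qquad
\alpha_+=\ip{m-v(t)}{\nu(t)}=\ip m{\nu(t)}
\]
are non-negative. Replacing both normals by $u$ we get
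\begin{equation}\label{eq:alpha}
0\leq\alpha_-+\alpha_+\leq\ip{v(s)-v(t)}u+\bigl(|u-\nu(s)|+|u-\nu(t)|\bigr)\,\omega(I),
\end{equation}
which proves \eqref{eq:mon}. By \eqref{eq:alpha} with $u=\nu(s)$, for \eqref{eq:wedge} it suffices to show $\beta(I)\leq\alpha_-+\alpha_+$.

If $\nu(s)=\nu(t)$ then $\gamma(s)$ and $\gamma(t)$ lie in the same supporting hyperplane. The segment between them avoids the interior of $K$, so $|m|=1$ and $\beta(I)=0$.

Otherwise let $\varphi\in(0,\frac\pi2)$ be the angle between the normals. The two tangent hyperplanes bound a wedge of opening $\pi-\varphi$ containing $K$. The points $\gamma(s)$ and $\gamma(t)$ lie on its two faces, at distances $a=\ell\alpha_+/\sin\varphi$ and $b=\ell\alpha_-/\sin\varphi$ from its edge. If $z$ is the distance between their projections to the edge, then
\[
\ell^2|m|^2=a^2+b^2+2ab\cos\varphi+z^2 .
\]
Unfolding the two faces gives a path between these points of length $\sqrt{(a+b)^2+z^2}$. It avoids the interior of $K$, so its length is at least $\ell$. Subtracting, we find
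\[
\beta(I)^2\leq\frac{2ab(1-\cos\varphi)}{\ell^2}=\frac{2\alpha_-\alpha_+}{1+\cos\varphi}\leq(\alpha_-+\alpha_+)^2.\qedhere
\]
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Few large oscillations}

The following statement replaces the bound on the winding number that we had on the cylinder.

\begin{Prop}\label{prop:few}
For every $a\in(0,1)$ there is a positive integer $M(a)$, depending only on $a$ and $n$, with the following property. Among any $M(a)$ non-overlapping subintervals of an interval $I$, at least one has oscillation at most $a\,\omega(I)$.
\end{Prop}

\begin{proof}
We may assume that $\omega=\omega(I)>0$ and that the subintervals $I_1,I_2,\dots$ have positive length. Number them so that their left endpoints satisfy $s_1<s_2<\cdots$. Put $\eps=a/20$. Partition the closed ball of radius $\omega$ about $v(s_1)$ into cells of diameter at most $\eps\omega$, and the unit sphere into cells of diameter at most $\eps$. The number of cells needed depends only on $a$ and $n$.

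Colour each pair $i<j$ by the three cells containing $v(s_i)$, $\nu(s_i)$ and $m([s_i,s_j])$. If $M(a)$ is large enough, Ramsey's theorem gives five indices all of whose pairs have the same colour. Let $t_1<t_2<t_3<t_4$ be the times $s_i$ belonging to the first four. At these times the velocities differ by at most $\eps\omega$ and the normals by at most $\eps$. So \eqref{eq:wedge} gives $\beta([t_i,t_j])\leq2\eps\omega$ for all $i<j$. Moreover, all the means $m([t_i,t_j])$ lie within $\eps\omega$ of $m=m([t_1,t_4])$.

On any interval, $v$ comes within one standard deviation of its mean. Hence there are $\rho\in[t_1,t_2]$ and $\tau\in[t_3,t_4]$ at which $|v-m|\leq3\eps\omega$. Applying \eqref{eq:valley} on $[t_1,t_4]$, we get $|v-m|\leq10\eps\omega$ on $[t_2,t_3]$. This interval contains one of the $I_i$, and then $\omega(I_i)\leq20\eps\omega=a\omega$.
\end{proof}

\subsection{Summing over all scales}\label{subsec:induction}

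Call an interval $I$ \textbf{$(d,\eps)$-flat} if there is a $d$-dimensional linear subspace $E\subset\R^n$ with $\dist(\nu(t),E)\leq\eps$ for all $t\in I$.

\begin{Prop}\label{prop:main}
For $d=0,\dots,n$ there are $\eps_d\in(0,1)$ and $\Gamma_d\geq1$, depending only on $d$ and $n$, such that every $(d,\eps_d)$-flat interval satisfies $\kappa(I)\leq\Gamma_d\,\omega(I)$.
\end{Prop}

For $d=0$ this is vacuous, with $\eps_0=\frac12$ and $\Gamma_0=1$. Let $d\geq1$, assume the statement for $d-1$, and abbreviate $\eps=\eps_{d-1}$, $\Gamma=\Gamma_{d-1}$. We fix the constants for the induction step in the following order:
\begin{equation}\label{eq:constants}
\begin{gathered}
M_1=M\Bigl(\frac\eps{512}\Bigr),\qquad \lambda=\frac{\eps}{2^{11}M_1\Gamma},\qquad P=\Bigl(\frac9\eps\Bigr)^n,\\
A=\frac{8P}{\lambda\eps},\qquad \delta=\frac1{128A},\qquad M_2=M(\delta),\qquad D_q=(6AM_2)^q .
\end{gathered}
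\end{equation}
Note that $A\geq\max(8,\Gamma)$ and $\delta\leq\lambda/2$. Cover the unit sphere by $Q$ closed caps of diameter at most $\delta$, and set
\[
\Gamma_d=D_Q,\qquad \eps_d=\frac\delta{M_2D_Q}\leq\frac\eps2 .
\]

Fix a $(d,\eps_d)$-flat interval $I_0$ and a corresponding subspace $E$. All intervals in the rest of this subsection lie in $I_0$. For a unit vector $e\in E$ we have $\dist(\nu,E\cap e^\perp)\leq\eps_d+|\ip\nu e|$. So the induction hypothesis gives
\begin{equation}\label{eq:drop}
|\ip\nu e|\leq\frac\eps2\ \text{ on $I$ for some unit }e\in E\quad\Longrightarrow\quad\kappa(I)\leq\Gamma\,\omega(I).
\end{equation}

We first show that $v$ cannot get far from its initial value while moving almost tangentially to the spheres about that value.

\begin{Lem}\label{lem:spheres}
Let $G$ be an interval, $z$ the value of $v$ at its left endpoint, and $\Omega\geq\omega(G)$. Suppose that on $G$
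\[
\dist(v-z,E)\leq\lambda\Omega,\qquad|\ip\nu{v-z}|\leq2\lambda\Omega .
\]
Then $\omega(G)\leq\Omega/8$.
\end{Lem}

\begin{proof}
Suppose not. Then $\Omega>0$, and $|v-z|$ exceeds $\Omega/16$ somewhere. Choose an interval $G'\subset G$ on which $|v-z|\geq\Omega/32$, with values $\Omega/32$ and $\Omega/16$ at its endpoints. Cut $G'$ from left to right into pieces of oscillation exactly $\eps\Omega/256$, and a last piece of at most this oscillation. By Proposition \ref{prop:few} there are at most $M_1$ pieces.

Take a point $t_0$ in one of the pieces, and let $x$ be the orthogonal projection of $v(t_0)-z$ to $E$. Then $|x|\geq\Omega/32-\lambda\Omega\geq\Omega/64$. For $t$ in the same piece,
\[
|\ip{\nu(t)}x|\leq|\ip{\nu(t)}{v(t)-z}|+\frac{\eps\Omega}{256}+\lambda\Omega
\leq\Bigl(3\lambda+\frac\eps{256}\Bigr)\Omega\leq\frac{\eps\Omega}{128}\leq\frac\eps2|x|.
\]
So \eqref{eq:drop} applies to every piece, and $\kappa(G')\leq M_1\Gamma\Omega$. Integrating the identity $\frac d{dt}|v-z|^2=-2k\ip\nu{v-z}$ over $G'$ now gives
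\[
\frac3{1024}\,\Omega^2\leq4\lambda\Omega\,\kappa(G')\leq4\lambda M_1\Gamma\,\Omega^2=\frac\eps{512}\,\Omega^2,
\]
which contradicts $\eps<1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
We show by a second induction, on $q=1,\dots,Q$, that
\begin{equation}\label{eq:inner}
\nu(I)\text{ meets at most $q$ caps}\quad\Longrightarrow\quad\kappa(I)\leq D_q\,\omega(I).
\end{equation}
The case $q=Q$, $I=I_0$ completes the step from $d-1$ to $d$.

If $\diam\nu(I)\leq1$ and $u\in\nu(I)$, then $-\ip{\dot v}u\geq k/2$ on $I$, so $\kappa(I)\leq2\omega(I)$. This covers $q=1$. Now let $q\geq2$, assume \eqref{eq:inner} for $q-1$, and let $\nu(I)$ meet exactly $q$ caps. Since $D_q\geq\max(2,\Gamma)$, we may assume that $\diam\nu(I)>1$ and that the hypothesis of \eqref{eq:drop} fails for $I$.

\medskip\noindent
\emph{Step 1: Blocks and runs.}
Starting at the left endpoint of $I$, cut off the shortest interval on which $\nu$ meets all $q$ caps, and repeat as long as possible. Call these intervals \emph{blocks}. The normals on a block form a set of diameter at least $1-2\delta$, so by uniform continuity the process stops. The remaining interval meets at most $q-1$ caps, and so does every proper initial segment of a block. By \eqref{eq:inner} for $q-1$ and continuity, $\kappa\leq D_{q-1}\omega$ holds for every block and for the remainder.

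Group the blocks into consecutive \emph{runs} $W_1,\dots,W_N$ of $M_2$ blocks each, leaving fewer than $M_2$ blocks at the end. Put $\omega_j=\omega(W_j)$ and $S=\sum_j\omega_j$. Then
\begin{equation}\label{eq:runs}
\kappa(W_j)\leq M_2D_{q-1}\,\omega_j,\qquad\kappa(I)\leq M_2D_{q-1}\bigl(S+\omega(I)\bigr).
\end{equation}
It therefore suffices to prove
\begin{equation}\label{eq:goal}
S\leq5A\,\omega(I).
\end{equation}
This is clear for $N\leq2$, so let $N\geq3$.

By Proposition \ref{prop:few}, each run $W_j$ contains a block $B_j$ with $\omega(B_j)\leq\delta\omega_j$. On $B_j$ the velocity is thus almost constant, while the normal comes within $\delta$ of every point of $\nu(I)$. Let $z_j$ be the value of $v$ at the right endpoint of $B_j$. For $1\leq j<N$ let $G_j$ be the interval, possibly a point, between $B_j$ and $B_{j+1}$, and put
\[
\Delta_j=z_j-z_{j+1},\qquad\Omega_j=\omega_j+\omega_{j+1}.
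\]
Then $\omega(W_j\cup W_{j+1})\leq\Omega_j$ and $\sum_j\Omega_j\leq2S$. Integrating $\dot v=-k\nu$ and using \eqref{eq:runs} we also get
\begin{equation}\label{eq:nearE}
\dist\bigl(v(s)-v(t),E\bigr)\leq\eps_dM_2D_{q-1}\Omega_j\leq\delta\Omega_j\qquad\text{for }s,t\in W_j\cup W_{j+1}.
\end{equation}

\medskip\noindent
\emph{Step 2: The increments $\Delta_j$ hardly cancel.}
Let $u\in\nu(I)$. Choose $s\in B_j$ and $t\in B_{j+1}$ whose normals are within $\delta$ of $u$. Since $|v(s)-z_j|+|v(t)-z_{j+1}|\leq\delta\Omega_j$, inequality \eqref{eq:mon} gives $\ip u{\Delta_j}\geq-3\delta\Omega_j$. Hence
\begin{equation}\label{eq:sign}
|\ip u{\Delta_j}|\leq\ip u{\Delta_j}+6\delta\Omega_j\qquad\text{for all }u\in\nu(I).
\end{equation}
Let $U$ be a maximal $\frac\eps4$-separated subset of $\nu(I)$. By volume comparison it has at most $P$ elements. As the hypothesis of \eqref{eq:drop} fails, we have $\max_{u\in U}|\ip ux|\geq\frac\eps4|x|$ for all $x\in E$. It follows that
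\[
\frac\eps4|x|\leq\sum_{u\in U}|\ip ux|+2\dist(x,E)\qquad\text{for all }x\in\R^n .
\]
For $x=\Delta_j$, by \eqref{eq:nearE} and \eqref{eq:sign}, the right hand side is at most $\sum_{u\in U}\ip u{\Delta_j}+8P\delta\Omega_j$. The sum $\sum_j\Delta_j=z_1-z_N$ has norm at most $\omega(I)$, so summing over $j$ yields
\begin{equation}\label{eq:sumDelta}
\sum_j|\Delta_j|\leq\frac{4P}\eps\bigl(\omega(I)+16\delta S\bigr).
\end{equation}

\medskip\noindent
\emph{Step 3: The increments control the gaps.}
Let $\sigma\in G_j$ and $u=\nu(\sigma)$, and choose $s,t$ as in Step 2. Applying \eqref{eq:mon} on $[s,\sigma]$ and on $[\sigma,t]$ gives
\[
\ip u{z_j-v(\sigma)}\geq-2\delta\Omega_j,\qquad\ip u{v(\sigma)-z_{j+1}}\geq-2\delta\Omega_j .
\]
The left hand sides add up to $\ip u{\Delta_j}$. Therefore
\[
|\ip{\nu(\sigma)}{v(\sigma)-z_j}|\leq|\Delta_j|+2\delta\Omega_j .
\]
If $|\Delta_j|\leq\lambda\Omega_j$, then this inequality and \eqref{eq:nearE} allow us to apply Lemma \ref{lem:spheres}, and $\omega(G_j)\leq\Omega_j/8$. Otherwise $\omega(G_j)\leq\Omega_j\leq|\Delta_j|/\lambda$. In both cases
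\begin{equation}\label{eq:gap}
\omega(G_j)\leq\frac{\Omega_j}8+\frac{|\Delta_j|}\lambda .
\end{equation}

\medskip\noindent
\emph{Step 4: Conclusion.}
For $1<j<N$ we have $W_j\subset G_{j-1}\cup B_j\cup G_j$, so $(1-\delta)\omega_j\leq\omega(G_{j-1})+\omega(G_j)$. Also $\omega_1,\omega_N\leq\omega(I)$. Summing, and using \eqref{eq:gap} and \eqref{eq:sumDelta}, we obtain
\[
(1-\delta)S\leq2\omega(I)+2\sum_j\omega(G_j)\leq2\omega(I)+\frac S2+A\bigl(\omega(I)+16\delta S\bigr).
\]
Since $16A\delta=\frac18$ and $\delta\leq\frac18$, this gives $S\leq4(2+A)\,\omega(I)\leq5A\,\omega(I)$, which is \eqref{eq:goal}.
\end{proof}

\subsection{The upper bounds}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Put $C_n=2\Gamma_n$. On a smooth hypersurface every interval is $(n,\eps_n)$-flat. So Proposition \ref{prop:main} and \eqref{eq:ends} give, for $I=[s,t]$ with $s<t$,
\begin{equation}\label{eq:final}
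\kappa(\gamma|_I)\leq C_n\bigl(|\dot\gamma(s)-m(I)|+|\dot\gamma(t)-m(I)|\bigr)\leq4C_n .
\end{equation}
Now let $\partial K$ be arbitrary. By Lemma \ref{lem:approx} and lower semicontinuity, \eqref{eq:final} holds for almost all $s<t$. Letting $s\to0$ and $t\to L$, and using lower semicontinuity again, we get $\kappa(\gamma)\leq4C_n$. This proves Theorem \ref{thm:A}.

In particular $\dot\gamma(s)\to\dot\gamma(0)$ and $\dot\gamma(t)\to\dot\gamma(L)$, so the same limit gives $\kappa(\gamma)\leq C_n\Theta(\gamma)$. Finally, $m$ is the average of $\dot\gamma$, so
\[
\Theta(\gamma)\leq\frac1L\int_0^L\bigl(|\dot\gamma(0)-\dot\gamma(t)|+|\dot\gamma(t)-\dot\gamma(L)|\bigr)\,dt\leq\kappa(\gamma).\qedhere
\]
\end{proof}

\subsection{The lower bound}

The constants \eqref{eq:constants} play no further role. Let $\Sph^{n-1}_+$ be the open hemisphere $\{\xi\in\R^n:|\xi|=1,\ \xi_1>0\}$. We call a smooth unit speed curve $w:[0,\ell]\to\Sph^{n-1}_+$ \textbf{expanding} if
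\[
\ip{w'(t)}{w(s)}<0\qquad\text{for all }s<t .
\]
Such a curve moves away from all its earlier points. Traversed backwards, it is self-contracted.

\begin{Lem}\label{lem:long}
For $n\geq2$, the supremum of the lengths of expanding curves in $\Sph^{n-1}_+$ is at least $\pi\,2^{(n-2)/2}$.
\end{Lem}

\begin{proof}
For $n=2$ every compact arc is expanding. Let $w$ be expanding in $\Sph^{n-1}_+$, of length $\ell$. Let $0<\mu<1$ and let $\zeta$ be a smooth periodic function with $|\zeta|\leq1$ and $|\zeta'|\leq\mu$. For small $\rho>0$ put
\[
z(t)=\rho\,\zeta(t/\rho),\qquad\tilde w=(w\cos z,\ \sin z)\in\Sph^n_+ .
\]
Let $h=t-s>0$. Since $|\ip{w'(t)}{w(s)}|\leq h$ and $1-\ip{w(t)}{w(s)}\leq h$, differentiation gives
\[
\ip{\tilde w'(t)}{\tilde w(s)}=\ip{w'(t)}{w(s)}+z'(t)\sin\bigl(z(s)-z(t)\bigr)+O(\rho h).
\]
The second term is at most $\min(\mu^2h,2\rho)$. The first term is $-h+O(h^2)$, so it is at most $-\mu h$ for $h$ below some $h_0>0$ independent of $\rho$. For $h\geq h_0$ it is bounded above by a negative constant. Hence the sum is negative for all $s<t$ if $\rho$ is small, and $\tilde w$ is expanding after reparametrisation by arc length.

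As $\rho\to0$, the length of $\tilde w$ tends to $\ell$ times the mean value of $\sqrt{1+\zeta'^2}$. Taking for $\zeta$ a smoothed triangle wave with slopes close to $\pm1$, we can make this factor as close to $\sqrt2$ as we like. The lemma follows by induction.
\end{proof}

We identify $\Sph^{n-1}_+$ with $\R^{n-1}$ using the coordinates $y=(\xi_2,\dots,\xi_n)/\xi_1$. Convexity and Hessians refer to these coordinates, while $\nabla$ denotes the gradient for the round metric.

\begin{Lem}\label{lem:potential}
Let $w:[0,\ell]\to\Sph_+^{n-1}$ be expanding and $0<a<b<\ell$. There is a smooth function $\phi$ on $\R^{n-1}$ with uniformly positive definite Hessian such that $\nabla\phi(w(t))$ is a positive multiple of $w'(t)$ for all $t\in[a,b]$.
\end{Lem}

\begin{proof}
Let $y(t)$ be the coordinates of $w(t)$. The function $\Lambda_t=w_1(t)\ip{w'(t)}\xi/\xi_1$ is affine in $y$. At $w(t)$ it vanishes and has gradient $w'(t)$. So $g(s,t)=\Lambda_t(y(s))$ satisfies, for some constants $B,c>0$,
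\[
|g(s,t)-(s-t)|\leq B(s-t)^2\ \text{ for all }s,t,\qquad g(s,t)\leq-c\,(t-s)\ \text{ for }s<t .
\]
Let $x=s-t$ and let $R$ be large. If $x\geq-2/(cR)$, Taylor's formula gives
\[
e^{Rx}-1-Rg\geq\bigl(\tfrac12e^{-2/c}R^2-BR\bigr)x^2\geq x^2 .
\]
If $x\leq-2/(cR)$ then $e^{Rx}-1-Rg\geq1\geq x^2/\ell^2$. Hence, for small constants $c_1,c_2>0$, the functions
\[
q_t(y)=e^{Rt}\bigl(1+R\Lambda_t(y)\bigr)+c_2|y-y(t)|^2
\]
satisfy $q_t(y(s))\leq q_s(y(s))-c_1(s-t)^2$ for all $s,t\in[0,\ell]$.

Put $\phi_0=\max_tq_t$. Then $\phi_0-c_2|y|^2$ is convex. At a point $y(s)$ with $0<s<\ell$, the maximum is attained only at $t=s$ and is non-degenerate. By the implicit function theorem $\phi_0$ is smooth near $y(s)$, and its gradient there is $Re^{Rs}w'(s)$.

Let $\chi$ be a cutoff function which equals $1$ near $y([a,b])$ and has compact support in an open set where $\phi_0$ is smooth. Let $\phi_1$ be a mollification of $\phi_0$. Its Hessian is at least $2c_2$, and we may take it as close as we like to $\phi_0$ in $C^2$ on the support of $\chi$. Then $\phi=\chi\phi_0+(1-\chi)\phi_1$ has the required properties.
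\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $w,a,b,\phi$ be as in Lemma \ref{lem:potential}. By Lemma \ref{lem:long} it suffices to show $\kappa_n\geq b-a$.

\medskip\noindent
\emph{Step 1: The body.}
Write $x=(x_1,x')\in\R\times\R^{n-1}$. For small $\eps>0$ let $K_\eps$ be the closure of
\[
\bigl\{x:\ x_1>0,\quad x_1\phi(x'/x_1)+\eps x_1\log x_1\leq0\bigr\}.
\]
Both summands are convex functions of $x$, so $K_\eps$ is convex. Since $\phi$ grows at least quadratically, $K_\eps$ is compact and the closure adds only the origin. In polar coordinates $x=r\xi$, the boundary minus the origin is the smooth hypersurface
\begin{equation}\label{eq:surface}
\psi(\xi)+\eps\log r=0,\qquad\psi=\phi+\eps\log\xi_1 .
\end{equation}

Put $\phi_a=\phi(w(a))$ and $\phi_b=\phi(w(b))$, so that $\min\phi<\phi_a<\phi_b$. Fix $c>0$ with $\phi_a-c>\min\phi$. The shell $Y=\{\phi_a-c\leq\phi\leq\phi_b+c\}$ is compact and contains no critical point of $\phi$. We have $|\psi-\phi|=O(\eps(1+|\phi|))$ on the whole hemisphere, so $Y$ contains $\{\phi_a-\frac c2\leq\psi\leq\phi_b\}$ for small $\eps$. On $Y$, uniformly for small $\eps$, the function $|\nabla\psi|$ is bounded away from zero and the field $X=\nabla\psi/|\nabla\psi|$ has bounded derivative.

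\medskip\noindent
\emph{Step 2: The path.}
Let $p=r_1w(a)$ be the point of \eqref{eq:surface} in direction $w(a)$, and let $r_0=e^{-\phi_b/\eps}<r_1$. Let $\gamma=r\xi$ be shortest among all curves in $\partial K_\eps$ from the set $\{r=r_0\}$ to $p$. It is a shortest path. It stays in $\{r\geq r_0\}$, so it is a smooth geodesic.

The gradient line of $\psi$ through $w(a)$ lifts to a competing curve. Its speed with respect to $r$ is $(1+\eps^2|\nabla\psi|^{-2})^{1/2}$, so its length is at most $2r_1$. Hence $r_0\leq r\leq3r_1$ along $\gamma$. By \eqref{eq:surface} it follows that $\xi$ stays in $Y$ when $\eps$ is small.

\medskip\noindent
\emph{Step 3: The Clairaut estimate.}
Decompose the velocity as
\[
v=\dot r\,\xi+r\dot\xi,\qquad r\dot\xi=\alpha X+\eta,\qquad\eta\perp\xi,\quad\eta\perp X .
\]
Differentiating \eqref{eq:surface} gives $\alpha=-\eps\dot r/|\nabla\psi|=O(\eps)$. On an exact cone, $r|\eta|$ would be Clairaut's integral, and as in \cite{GL} we estimate its variation. The normal to \eqref{eq:surface} lies in the span of $\xi$ and $X$, so
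\[
0=\ip{\dot v}\eta=\dot r\ip{\dot\xi}\eta+\alpha\ip{\dot X}\eta+\ip{\dot\eta}\eta .
\]
Since $r|\dot X|=O(|\eta|+\eps)$, there is a constant $B>0$ independent of $\eps$ with
\begin{equation}\label{eq:eta}
\frac r2\,\frac d{dt}|\eta|^2\leq-\dot r\,|\eta|^2+B\eps\,|\eta|\bigl(|\eta|+\eps\bigr).
\end{equation}
The path leaves $\{r=r_0\}$ orthogonally, so initially $\eta=0$ and $\dot r\geq0$. As long as $|\eta|\leq8B\eps^2$, the identity $\dot r^2=1-\alpha^2-|\eta|^2$ and continuity give $\dot r\geq\frac12$. The right hand side of \eqref{eq:eta} is then negative when $|\eta|=8B\eps^2$, for small $\eps$. So $|\eta|\leq8B\eps^2$ and $\dot r\geq\frac12$ along all of $\gamma$.

\medskip\noindent
\emph{Step 4: The limit.}
We may now use $\psi=-\eps\log r$ as the parameter on $\gamma$, and we find
\[
\frac{d\xi}{d\psi}=-\frac{\alpha X+\eta}{\eps\dot r}=\frac{\nabla\phi}{|\nabla\phi|^2}+O(\eps),\qquad v=\xi+O(\eps).
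\]
The parameter ranges over $[\psi(w(a)),\phi_b]$. At its left end $\xi=w(a)$, and $\psi(w(a))\to\phi_a$ as $\eps\to0$. The curve $w|_{[a,b]}$, parametrised by the value of $\phi$, solves the limiting equation with the same initial point. By Gronwall's inequality $\xi$, and hence $v$, converges uniformly to this curve. The total curvature of $\gamma$ is the length of the curve $v$, and length is lower semicontinuous. Therefore $\liminf_{\eps\to0}\kappa(\gamma)\geq b-a$.
\end{proof}

\section{Discussion}\label{sec:disc}

\subsection{The constant $\kappa_n$}

The proof of Theorem \ref{thm:A} is effective. However, each passage through \eqref{eq:constants} costs several exponentials, so the resulting bound is a tower whose height is linear in $n$. We have not determined the order of growth of $\kappa_n$, and Theorem \ref{thm:C} suggests the following question.

\begin{Quest}
Is there an absolute constant $C$ such that $\kappa_n\leq C^n$ for all $n$?
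\end{Quest}

\subsection{Why shortest paths, and why convexity?}

In the smooth case, minimality is used only for \eqref{eq:wedge}, and this inequality is used only in Proposition \ref{prop:few}. For one full turn of a helix on a cylinder, the right hand side of \eqref{eq:wedge} vanishes and the left hand side does not. This is the point at which the proof fails for general geodesics, as it must.

Convexity cannot be dropped either. On the hypersurface $x_n=\sin x_1$, the curves along which $x_2,\dots,x_{n-1}$ are constant are shortest between any two of their points, and their total curvature is unbounded.

\end{document}
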